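\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,fullpage}
\usepackage[all]{xy}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\BA}{\mathbb A}\newcommand{\BM}{\mathbb M}\newcommand{\BO}{\mathbb O}
\newcommand{\BQ}{\mathbb Q}\newcommand{\BW}{\mathbb W}\newcommand{\BZ}{\mathbb Z}
\newcommand{\CC}{\mathcal C}\newcommand{\CG}{\mathcal G}\newcommand{\CH}{\mathcal H}
\newcommand{\CJ}{\mathcal J}\newcommand{\CO}{\mathcal O}\newcommand{\CP}{\mathcal P}
\newcommand{\CT}{\mathcal T}\newcommand{\CU}{\mathcal U}\newcommand{\CZ}{\mathcal Z}
\newcommand{\fA}{\mathfrak A}\newcommand{\fD}{\mathfrak D}\newcommand{\fM}{\mathfrak M}
\newcommand{\fS}{\mathfrak S}\newcommand{\fm}{\mathfrak m}\newcommand{\fa}{\mathfrak a}
\newcommand{\sS}{\mathscr S}\newcommand{\sG}{\mathscr G}\newcommand{\sT}{\mathscr T}
\newcommand{\sK}{\mathsf K}\newcommand{\sL}{\mathsf L}
\newcommand{\bG}{\mathbf G}\newcommand{\rK}{\mathrm K}
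\newcommand{\GL}{\mathrm{GL}}\newcommand{\Gr}{\mathrm{Gr}}\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\Art}{\mathrm{Art}}\newcommand{\Nor}{\mathrm{Nor}}
\newcommand{\dR}{\mathrm{dR}}\newcommand{\cris}{\mathrm{cris}}\newcommand{\Ainf}{A_{\mathrm{inf}}}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Spd}{Spd}\DeclareMathOperator{\Res}{Res}\DeclareMathOperator{\End}{End}
\newcommand{\wh}{\widehat}\newcommand{\wt}{\widetilde}\newcommand{\ol}{\overline}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Higher local model diagrams and a Serre--Tate theorem]{Higher local model diagrams and a Serre--Tate theorem for Shimura varieties with parahoric level structure}
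\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the canonical integral model of a Shimura variety of abelian type, at any parahoric level and any prime, including $p=2$. We show that it has a tower of smooth local model diagrams, the $n$-th of which records Frobenius modulo $p^n$ as well as the Hodge filtration. We also show that its complete local rings are the universal deformation rings of Dieudonn\'e displays with parahoric structure group. This strengthens the conclusion of a theorem of Yang and removes its hypotheses.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background}
Fix a prime $p$, a Shimura datum $(\bG,X)$ of abelian type, and a parahoric subgroup $\rK_p^\circ\subset\bG(\BQ_p)$. Let $E$ be the completion of the reflex field at a place above $p$. Write $\Sh$ for the Shimura variety over $E$ of level $\rK_p^\circ\rK^p$, with $\rK^p\subset\bG(\BA_f^p)$ sufficiently small. Put $G=\bG^{\mathrm{ad}}_{\BQ_p}$. Let $\CG$ be the parahoric group scheme of $G$ determined by $\rK_p^\circ$, and $\mu$ the Hodge cocharacter. Let $\BM$ be the local model over $\CO_E$ \cite{SW,AGLR,GL}. It is a normal flat projective model of the flag variety $X_\mu$, with an action of $\CG$.

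The de Rham realization is a $G$-torsor $P_\dR$ over $\Sh$, and its Hodge filtration is an equivariant map $q\colon P_\dR\to X_\mu$. A \emph{local model diagram} for an integral model $\sS$ of $\Sh$ is an extension
\begin{equation}\label{eq-lmd}
\sS\longleftarrow\wt\sS\longrightarrow\BM
\end{equation}
in which the left arrow is a $\CG$-torsor and the right arrow is equivariant and smooth.

For $p>2$, models with such a diagram were constructed by Kisin, Pappas and Zhou \cite{KP,KPZ}. For $p=2$, the hyperspecial case is due to Kim--Madapusi \cite{KM}. Yang \cite[Theorem 1.2]{Ya} obtained a diagram for $p=2$ in two further cases:
\begin{itemize}
\item[(A)] the group is unramified, there is no factor of type $D^{\mathbb H}$, and $\rK_p^\circ$ lies in a hyperspecial subgroup;
\item[(B)] the group is a ramified unitary similitude group of signature $(2m,1)$, and $\rK_p^\circ$ is special.
\end{itemize}
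All these models are canonical in the sense of Pappas--Rapoport \cite{PR24}. Following \cite{PR24,DvHKZ,DY}, Mao--Wu \cite[Theorem D]{MW} proved that canonical models exist for all data of abelian type, all $p$ and all $\rK_p^\circ$. As they point out, their construction gives no new local model diagrams.

From now on $\sS$ is the canonical model. It is normal and flat over $\CO_E$. As $\rK^p$ varies, these models form a $\bG(\BA_f^p)$-equivariant tower with finite \'etale transition maps, whose limit has the extension property for discrete valuation rings of mixed characteristic.

The diagram \eqref{eq-lmd} does not see Frobenius. For the modular curve of level prime to $p$ it expresses smoothness, but not the fact that the Hasse invariant has simple zeros. Nor does it say what the points of $\sS$ with values in an artinian ring classify. We prove a theorem which contains both kinds of information.

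\subsection{Main results}
For $n\ge0$, let $\CG_n$ be the Greenberg transform $S\mapsto\CG(W_n(S))$. It is a smooth affine group scheme over $\BZ_p$, with $\CG_0=1$ and $\CG_1=\CG$. The ghost components identify its generic fiber with $G^n$. Let $P_\dR^{n+1}$ be the $(n+1)$-fold fiber product of $P_\dR$ over $\Sh$, and consider
\begin{equation}\label{eq-generic}
\Sh\longleftarrow P_\dR^{n+1}\longrightarrow X_\mu\times G^n,\qquad
(e_0,\dots,e_n)\longmapsto\bigl(q(e_0),\,e_0^{-1}e_1,\dots,e_{n-1}^{-1}e_n\bigr).
\end{equation}
The right arrow is equivariant if $(h_0,\dots,h_n)\in G^{n+1}$ acts on the source by $e_i\mapsto e_ih_i^{-1}$ and on the target by
\begin{equation}\label{eq-action}
\bigl(m,(\Psi_i)_{0\le i<n}\bigr)\longmapsto\bigl(h_0m,(h_i\Psi_ih_{i+1}^{-1})_{0\le i<n}\bigr).
\end{equation}
In \S\ref{sub-higher} we construct from $(\CG,\mu)$ a model $\BM_n$ of $X_\mu\times G^n$, the \emph{$n$-th local model}. It is a $\CG_n$-torsor over $\BM_0=\BM$, and \eqref{eq-action} extends to an action of $\CG_{n+1}$ on it. Its $\ol{\mathbb F}_p$-points are the $\mu$-admissible Frobenius elements, taken modulo the $n$-th congruence subgroup, and the action on them is twisted conjugation.

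\begin{thm}\label{thm-main}
Let $p$ be any prime, $(\bG,X)$ any Shimura datum of abelian type, and $\rK_p^\circ$ any parahoric subgroup.
\begin{enumerate}
\item For every $n\ge0$, the diagram \eqref{eq-generic} extends to a diagram of $\CO_E$-schemes
\[
\xymatrix{&\wt\sS_n\ar[ld]_{\pi_n}\ar[rd]^{q_n}&\\ \sS&&\BM_n,}
\]
where $\pi_n$ is a $\CG_{n+1}$-torsor, and $q_n$ is $\CG_{n+1}$-equivariant and smooth of relative dimension $\dim G$. These diagrams are compatible with change of $n$ and $\rK^p$, and with the action of $\bG(\BA_f^p)$.
\item Let $x\in\sS(\ol{\mathbb F}_p)$. Consider the deformations of the Dieudonn\'e $(\CG,\mu)$-display of $x$ over artinian local $\CO_{\breve E}$-algebras with residue field $\ol{\mathbb F}_p$ (Definition \ref{def-deform}). They have no nontrivial automorphisms, and they are pro-represented by the complete local ring of $\sS_{\CO_{\breve E}}$ at $x$.
\item For every finite extension $k'$ of the residue field of $E$ and every $x\in\sS(k')$, there is $z\in\BM(k')$ such that the pointed schemes $(\sS,x)$ and $(\BM,z)$ have a common \'etale neighborhood.
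\end{enumerate}
\end{thm}

The case $n=0$ of (1), together with (3) and the properties of $\sS$ recalled above, gives Yang's theorem without (A) or (B). The strengthening consists of (1) for $n\ge1$ and the Serre--Tate theorem (2). One consequence is that every stratification defined by a truncation of Frobenius has a local model. Put $k=\ol{\mathbb F}_p$.

\begin{corollary}\label{cor-strata}
Let $Y\subset\BM_{n,k}$ be a reduced locally closed $\CG_{n+1}$-stable subscheme, and define $\sS_Y\subset\sS_k$ by $\pi_n^{-1}(\sS_Y)=q_n^{-1}(Y)$. Then $\sS_Y$ is reduced, and its closure is $\sS_{\ol Y}$. It is smooth, normal or Cohen--Macaulay whenever $Y$ is. In particular, the EKOR strata of \cite{HR} are smooth, and the closure of each is a union of EKOR strata.
\end{corollary}

\begin{remark}
The closest earlier results are due to Pappas \cite{Pa} and Hoff \cite{Ho}. Pappas introduced parahoric displays over $p$-torsion free rings. Hoff extended them to other rings, studied their deformations, and obtained smooth maps to stacks of truncated displays. Both apply this to the Kisin--Pappas models of Hodge type, so $p>2$. The stack $[\BM_n/\CG_{n+1}]$ is an adjoint version, over $\CO_E$, of Hoff's stacks. Related results are Lau's smoothness theorem for $\GL_n$ \cite{La13} and the work of Shen--Yu--Zhang on EKOR strata for $p>2$ \cite{SYZ}. At hyperspecial level, a Serre--Tate theorem for all $p$ is proved by Madapusi--Youcis \cite{MY}.
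\end{remark}

\begin{remark}
We do not treat Shimura data beyond abelian type. As in \cite[Theorem 1.2]{Ya}, the structure group is the adjoint one. We also do not prove the Grothendieck--Messing form of (2), in which the torsor $\wt\sS_0$ would be a crystal. In particular, we do not decide whether \emph{very good} Hodge embeddings, in the sense of \cite{KPZ,Ya}, always exist for $p=2$.
\end{remark}

\subsection{Strategy of the proof}
Let $A$ and $R$ be corresponding complete local rings of $\sS$ and $\BM$. In \cite{KP,KPZ,Ya} one looks for a single versal display over $R$, and this is where very good embeddings are needed. We use all displays at once. Displays with a trivialization of the underlying torsor form a functor $\sL\simeq\Spf R\times\sK$, where $\sK$ is a formally smooth group of infinite dimension. We prove that twisted conjugation gives an isomorphism
\[
\sK\times\Spf A\xrightarrow{\ \sim\ }\sL .
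\]
Both sides are increasing unions of formal spectra of normal rings. It is therefore enough to compare them on normal rings, which can be done with the period map on the generic fiber. This isomorphism is (2), and its truncations give the smoothness in (1). It is a scheme-theoretic counterpart of Gleason's correspondence of v-sheaves between tubular neighborhoods \cite{Gl}.

The argument uses a Hodge embedding only locally at $p$, where we are free to choose a convenient one. A criterion for extending torsors, combined with a theorem of G\"uthge \cite{Gu}, then produces the global diagrams.

\subsection{Organization}
Section \ref{sec-displays} collects what we need about the Zink ring and $p$-divisible groups. Section \ref{sec-deform} contains the deformation theory. In \S\ref{sec-global} we construct $\BM_n$ and $\wt\sS_n$ and prove the results above. The local Hodge embedding is constructed in Appendix \ref{app}.

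\subsection*{Notations}
We put $W=W(k)$, $K_0=W[1/p]$ and $\CO=\CO_{\breve E}$. Let $C$ be a completed algebraic closure of $\breve E$. The letter $L$ denotes a finite extension of $\breve E$ in $C$. All Frobenius lifts are written $\varphi$, and $w_i$ is the $i$-th ghost map.

Let $\Art$ be the category of artinian local $\CO$-algebras with residue field $k$. Let $\Nor$ be the category of normal, flat, complete noetherian local $\CO$-algebras with residue field $k$. For a functor $F$ on $\Art$ and $B\in\Nor$, we put $F(B)=\varprojlim F(B/\fm_B^r)$. A \emph{point} of $B$ is an $\CO$-algebra map $s\colon B\to\CO_L$.

\section{\texorpdfstring{$p$}{p}-divisible groups and Dieudonn\'e displays}\label{sec-displays}

\subsection{The Zink ring}
For $S\in\Art$, the Zink ring is $\BW(S)=W\oplus\wh W(\fm_S)\subset W(S)$. The ideal $\wh W(\fm_S)$ consists of the finite sums $\sum V^i[a_i]$ with $a_i\in\fm_S$. Each of its elements is nilpotent and is killed by a power of $\varphi$.

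For $B\in\Nor$ we have $\BW(B)=W\oplus\wh W(\fm_B)$, where the components of an element of $\wh W(\fm_B)$ lie in $\fm_B$ and tend to $0$. This ring is local and $p$-torsion free. A smooth surjective affine morphism is surjective on $\BW(B)$-points: one lifts first to $W$, and then successively to the rings $\BW(B/\fm_B^r)$.

Let $D_B$ be the rigid generic fiber of $\Spf B$. By \cite[\S7]{dJ}, it is reduced and connected, and
\begin{equation}\label{eq-dJ}
B=\{f\in\CO(D_B): |f(s)|\le1\text{ for all points }s\}.
\end{equation}
Put $\BO(B)=W(\CO(D_B))$. It contains $W(B)[1/p]$, and the ghost maps identify it with $\CO(D_B)^{\mathbb N}$. The next two lemmas are variants of arguments in \cite{Pa} and \cite[\S3.2]{KP}.

\begin{lemma}\label{lem-pointwise}
If $f\in\BO(B)$ satisfies $f(s)\in\BW(\CO_L)$ for all points $s$, then $f\in\BW(B)$.
\end{lemma}
\begin{proof}
The Witt components $f_i$ lie in $B$ by \eqref{eq-dJ}. After subtracting an element of $W$, they lie in $\fm_B$, and $f_i(s)\to0$ for every $s$. The finite intersections of the ideals $s^{-1}(p^N\CO_L)$ form a filtered family with intersection $0$. By Chevalley's lemma, each $\fm_B^r$ contains one of them. Hence $f_i\to0$.
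\end{proof}

Let $\Lambda$ be a finite free $\BZ_p$-module, and write $\GL=\GL(\Lambda)$.

\begin{lemma}\label{lem-coset}
Let $\ol\CH\subset\GL$ be a smooth closed subgroup scheme with reductive generic fiber $H$. Let $g\in\GL(\BO(B))$, and suppose that $g(s)\in\GL(\BW(\CO_L))\,H(\BO(\CO_L))$ for all points $s$. Then $g\in\GL(\BW(B))\,H(\BO(B))$.
\end{lemma}
\begin{proof}
The quotient $Y=\GL/\ol\CH$ is a scheme \cite{Ana}. Tensors cutting out $\ol\CH$ \cite[Proposition 1.3.2]{Ki10} give a monomorphism from $Y$ to an affine space. So $Y$ is quasi-affine, that is, open in $\Spec\CO(Y)$.

By Lemma \ref{lem-pointwise}, the map $\CO(Y)\to\BO(B)$ given by $g$ takes values in $\BW(B)$. Specializing at one point $s$, we see that the closed point of $\Spec\BW(B)$ maps into $Y$. Thus $g$ defines an element of $Y(\BW(B))$. It lifts to $\GL(\BW(B))$, because $\GL\to Y$ is smooth, surjective and affine.
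\end{proof}

For a smooth affine group scheme $\CJ$ over $\BZ_p$, put
\[
\sK_\CJ(S)=\ker\bigl(\CJ(\BW(S))\to\CJ(W)\bigr).
\]
\'Etale coordinates along the unit section identify $\sK_\CJ(S)$ with a finite power of $\wh W(\fm_S)$.

We call a functor on $\Art$ \emph{ind-normal} if it is an increasing union of subfunctors $\Spf B_N$ with $B_N\in\Nor$. A morphism out of such a functor is determined by its effect on $B$-points for $B\in\Nor$. For $B\in\Nor$, the product of $\Spf B$ with finitely many functors $\sK_\CJ$ is ind-normal. Indeed, the subfunctor where all Witt components of index $\ge N$ vanish is the formal spectrum of a power series ring over $B$.

\begin{lemma}\label{lem-ind}
Let $F_1\to F\leftarrow F_2$ be morphisms of functors on $\Art$, with $F_1$ ind-normal. Suppose that for all $B\in\Nor$ the map $F_2(B)\to F(B)$ is injective, and that its image contains the image of $F_1(B)$. Then there is a unique morphism $F_1\to F_2$ over $F$.
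\end{lemma}
\begin{proof}
The tautological element of $F_1(B_N)$ determines a unique element of $F_2(B_N)$ with the same image in $F(B_N)$. By uniqueness, these elements are compatible as $N$ varies.
\end{proof}

\subsection{Lau's classification and the period matrix}\label{sub-Lau}
For every $p$, Lau \cite[Corollary 5.4]{La14} gives a covariant equivalence between $p$-divisible groups and Dieudonn\'e displays $(N,N_1,F,F_1)$ over $S\in\Art$, compatible with base change. See \cite[\S2]{Ya} for an account that includes $p=2$.

Fix a $p$-divisible group $\sG_0$ over $k$, and identify the module underlying its display with $\Lambda_W$. Let $U$ be its universal deformation ring over $\CO$. Let $\sL_\GL(S)$ be the set of display structures on $\Lambda_{\BW(S)}$ which lift the given one. By Lau's theorem, $\sK_\GL(S)$ acts freely on $\sL_\GL(S)$ by transport of structure, and the quotient is $(\Spf U)(S)$.

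Over $B\in\Nor$, and over $k$, these structures have a matrix description \cite[Lemma 2.10]{Ya}. The submodule $N_1$ is the preimage of a direct summand $m\subset\Lambda_B$, which we view as a point of a Grassmannian $\Gr$. Let $\wt N_1(m)\subset\Lambda_{\BW(B)}$ be the span of $\varphi(N_1)$. If $N'\oplus N''$ is a normal decomposition, with $N'$ lifting $m$, then
\begin{equation}\label{eq-tilde}
\wt N_1(m)=\varphi^*N'\oplus\vartheta\,\varphi^*N''.
\end{equation}
Here $\vartheta=p$ for $p>2$, and $\vartheta=2-[4]\in 2W(\BZ_2)^\times$ for $p=2$. Writing $F_1=\Psi\varphi$, a display structure is the same as a pair
\[
\ell=(m,\Psi)\in\Gr(B)\times\GL(W(B)[1/p])\quad\text{with}\quad\Psi\wt N_1(m)=\Lambda_{\BW(B)}.
\]
Thus $\Psi^{-1}$ has entries in $\BW(B)$, and $p\Psi$ has entries in $W(B)$. Transport of structure is given by
\begin{equation}\label{eq-conj}
h\cdot(m,\Psi)=\bigl(w_0(h)m,\ h\Psi\varphi(h)^{-1}\bigr).
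\end{equation}
Let $b\in\GL(K_0)$ be the matrix $\Psi$ of $\sG_0$. Put $\Psi^{(r)}=\Psi\varphi(\Psi)\cdots\varphi^{r-1}(\Psi)$.

\begin{lemma}\label{lem-delta}
For $\ell=(m,\Psi)\in\sL_\GL(B)$, the limit $\delta(\ell)=\lim_r\Psi^{(r)}(b^{(r)})^{-1}$ exists in $\GL(\BO(B))$, each ghost component converging uniformly on affinoids. We have
\[
\Psi=\delta(\ell)\,b\,\varphi(\delta(\ell))^{-1},\qquad \delta(h\cdot\ell)=h\,\delta(\ell)\quad\text{for }h\in\sK_\GL(B).
\]
If $b$ and $\Psi$ lie in a closed subgroup $H\subset\GL_{\BQ_p}$, then so does $\delta(\ell)$.
\end{lemma}
\begin{proof}
Let $a\in\wh W(\fm_B)$. On an affinoid of $D_B$, the norms of the $a_i$ tend to $0$ and have a common bound less than $1$. Hence
\[
p^{-r}w_r(a)=\sum_{j=0}^rp^{-j}a_{r-j}^{p^j}\longrightarrow0 .
\]
The difference of two consecutive terms of our sequence is $\Psi^{(r+1)}\varphi^r(b^{-1}-\Psi^{-1})(b^{(r)})^{-1}$. It tends to $0$, since $b^{-1}-\Psi^{-1}$ has entries in $\wh W(\fm_B)$, while $p^{r+1}\Psi^{(r+1)}$ and $(b^{(r)})^{-1}$ are integral. By symmetry, the inverses converge too. The same estimate gives $\Psi^{(r)}\varphi^r(h^{-1}-1)(b^{(r)})^{-1}\to0$, which proves the second formula. The remaining claims follow from the definition.
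\end{proof}

\subsection{Comparison with Breuil--Kisin modules}\label{sub-BK}
Let $\fS=W[[u]]$. Choose a uniformizer $\varpi$ of $L$, with Eisenstein polynomial $\xi\in\fS$. There are Frobenius equivariant maps $\fS\to\Ainf(\CO_C)\to W(\CO_C)$ with $u\mapsto[\varpi^\flat]\mapsto[\varpi]$. Their composite factors through a map $\kappa\colon\fS\to\BW(\CO_L)$, and $\kappa(\varphi(\xi))\in\vartheta\,\BW(\CO_L)^\times$ \cite[\S6]{La14}.

For a lattice $T$ in a crystalline representation of the Galois group of $L$, let $\fM(T)$ be its covariant Breuil--Kisin module \cite[Theorem 1.2.1]{Ki10}. Put $\fD(T)=\varphi^*\fM(T)$. We use the following facts, which hold for all $p$.
\begin{itemize}
\item[(K1)] We have $(\fD/u)[1/p]=D_\cris(T)$ and $(\fD/\xi)[1/p]=D_\dR(T)$. The isomorphism $D_\cris\otimes L\simeq D_\dR$ is the value at $u=\varpi$ of the Frobenius equivariant analytic section of $\fD\to\fD/u$ \cite[\S1.2]{Ki06}.
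\item[(K2)] If $T=T_p\sG$, then $\xi\fD\subset\fM\subset\fD$, and $\fM/\xi\fD$ is the Hodge filtration. The display of $\sG$ is the base change of the window $(\fD,\fM)$ along $\kappa$, compatibly with the crystalline comparison isomorphism. See \cite[Theorem 2.12]{KM} and \cite[Corollary 2.19]{Ya}. We need this only up to multiplying Frobenius and the comparison isomorphism by scalar units. This absorbs the Tate twist between the covariant and contravariant statements.
\item[(K3)] For a parahoric group scheme $\CJ$, every $\CJ$-torsor on the punctured spectrum of $\fS$ is trivial \cite{Ans}. Consequently, a crystalline representation with values in $\CJ(\BZ_p)$ gives a trivial $\CJ$-torsor over $\fS$ \cite[\S3.3]{KP}. Its base change to $\Ainf(\CO_C)$ is the Breuil--Kisin--Fargues torsor of the associated shtuka \cite[\S4.4]{BMS}, \cite[\S\S2.5--2.6]{PR24}.
\end{itemize}

Let $\sG$ be a deformation of $\sG_0$ over $\CO_L$, and let $\epsilon\colon\Lambda_{K_0}\simeq D_\cris(T_p\sG)$ be the resulting identification. Choose $e\colon\Lambda_\fS\simeq\fD(T_p\sG)$ lifting $\epsilon$. Let $m_e$ be the Hodge filtration and $\Psi_e\in\GL(\fS[1/\varphi(\xi)])$ the Frobenius in this basis.

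\begin{lemma}\label{lem-BK}
For some $c\in\BW(\CO_L)^\times$, the deformation $\sG$ is represented by $\ell_e=(m_e,c\,\kappa(\Psi_e))\in\sL_\GL(\CO_L)$. Up to a scalar, the basis $e\bmod\xi$ of $D_\dR(T_p\sG)$ equals $\epsilon\,w_0(\delta(\ell_e))^{-1}$.
\end{lemma}
\begin{proof}
The first claim is (K2). Write the section in (K1) as $\epsilon\mapsto ed$. Then $d(0)=1$ and
\[
d=\Psi_e^{(r)}\,\varphi^r(d)\,\bigl(\Psi_e(0)^{(r)}\bigr)^{-1}
\]
for all $r$. At $u=\varpi$ we have $\varphi^r(d)-1=O(|\varpi|^{p^r})$. Letting $r\to\infty$ shows that $d(\varpi)$ is a scalar multiple of $w_0(\delta(\ell_e))$.
\end{proof}

Let $\operatorname{per}\colon D_U\to\Gr^{\mathrm{an}}$ be the Grothendieck--Messing period map, which is \'etale \cite[Proposition 5.17]{RZ}. If $\ell=(m,\Psi)\in\sL_\GL(B)$ induces $f_\ell\colon D_B\to D_U$, then Lemmas \ref{lem-delta} and \ref{lem-BK} give
\begin{equation}\label{eq-per}
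\operatorname{per}\circ f_\ell=w_0(\delta(\ell))^{-1}m .
\end{equation}

\section{Deformation theory}\label{sec-deform}

\subsection{Local models and local Hodge embeddings}\label{sub-local}
Let $(\CG,\mu)$ be as in the introduction. We use the sign conventions of \cite{PR24}. Thus $X_\mu$ is the orbit of $\mu(\xi)$ in the $B_\dR^+$-Grassmannian. A shtuka $\CP$ is bounded by $\mu$ if, after $\varphi^*\CP$ is trivialized, the modification $\CP$ is a point of $\BM$.

Theorem \ref{thm-app} provides the following data.
\begin{itemize}
\item A parahoric group scheme $\CH$, with generic fiber $H$, and a smooth surjection $\CH\to\CG$ with central kernel $\CZ$.
\item A lift of $\mu$ to $H$ with the same reflex field, again written $\mu$.
\item A representation $\CH\to\GL=\GL(\Lambda)$ on which $\mu$ has weights in $\{0,1\}$. It identifies $\CH$ with the neutral component of a closed quasi-parahoric subgroup scheme $\ol\CH$, and $H$ contains the scalars.
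\end{itemize}
The scheme $\BM$ is also the local model of $(\CH,\mu)$ \cite[Proposition 21.5.1]{SW}. So there is a map $\BM\to\Gr$, which is a closed immersion on generic fibers. The Kottwitz invariant is constant on $\BM(k)\subset H(K_0)/\CH(W)$ and injective on $\ol\CH(W)/\CH(W)$. Hence $\BM\to\Gr$ is injective on $k$-points, and it is therefore finite.

Let $\CJ$ be $\CG$ or $\CH$, with generic fiber $J$. Let $m\in\BM(\CO_L)=X_\mu(L)$ be defined by a cocharacter $\mu_m$ over $L$. Modify the trivial torsor on the punctured spectrum of $\fS$ by $\mu_m(\xi)$ at the point $\xi=0$. By (K3), the result is represented by an element $g_m\in\CJ(\fS[1/\xi])$, unique up to right multiplication by $\CJ(\fS)$. Its image in $\CJ(\Ainf(\CO_C)[1/\xi])$ represents $m$ in the v-sheaf local model. In particular, $g_y:=g_m(0)$ represents the specialization $y\in J(K_0)/\CJ(W)$ of $m$. Put
\[
\CC^\CJ_m=\CJ(\BW(\CO_L))\cdot\kappa(\varphi(g_m))^{-1}\subset J(W(\CO_L)[1/p]),\qquad
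\CC^\CJ_y=\CJ(W)\cdot\varphi(g_y)^{-1}\subset J(K_0).
\]

\begin{lemma}\label{lem-C}
\begin{enumerate}
\item The set $\CC^\CH_m$ consists of those $\Psi\in H(W(\CO_L)[1/p])$ which satisfy $\Psi\wt N_1(m)=\Lambda_{\BW(\CO_L)}$ and reduce to an element of $\CC^\CH_y$.
\item The set $\CC^\CJ_m$ does not depend on $\varpi$ and is compatible with enlarging $L$. For $h\in\CJ(\BW(\CO_L))$ we have $\CC^\CJ_m\,\varphi(h)^{-1}=\CC^\CJ_{w_0(h)m}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The module $g_m\Lambda_\fS$ is the preimage of $m$ in $\Lambda_\fS$. So it has the form $N'\oplus\xi N''$, where $\Lambda_\fS=N'\oplus N''$. By \eqref{eq-tilde}, we get $\kappa(\varphi(g_m))\Lambda_{\BW(\CO_L)}=\wt N_1(m)$. This proves one inclusion. Conversely, if $\Psi$ satisfies the two conditions, then $\Psi\kappa(\varphi(g_m))$ lies in $\ol\CH(\BW(\CO_L))$ and reduces into $\CH(W)$. As $\CH$ is open in $\ol\CH$, this element lies in $\CH(\BW(\CO_L))$.

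(2) For $\CH$ this follows from (1). The set $\CC^\CG_m$ is the image of $\CC^\CH_m$, because $\CH\to\CG$ is surjective on $\BW(\CO_L)$-points.
\end{proof}

\subsection{Dieudonn\'e displays with parahoric structure}
Fix $y\in\BM(k)$ and $b\in\CC_y^\CG$. Lift $b$ to $\CC_y^\CH$, keeping the same letter. The pair $(y,b)$ defines a display structure on $\Lambda_W$, so \S\ref{sub-Lau} applies. Let $R\in\Nor$ be the complete local ring of $\BM_\CO$ at $y$, and let $m_R\in\BM(R)$ be the tautological point.

For $B\in\Nor$, let $\sL_\CJ(B)$ be the set of pairs $(m,\Psi)\in\BM(B)\times J(W(B)[1/p])$ which reduce to $(y,b)$ and satisfy $\Psi(s)\in\CC^\CJ_{m(s)}$ for all points $s$. The group $\sK_\CJ(B)$ acts on this set by \eqref{eq-conj}. By Lemma \ref{lem-C}(1) and Lemma \ref{lem-pointwise},
\begin{equation}\label{eq-LH}
\sL_\CH(B)=\{(m,\Psi)\in\sL_\GL(B): m\in(\Spf R)(B),\ \Psi\in H(W(B)[1/p])\}.
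\end{equation}

\begin{prop}\label{prop-L}
\begin{enumerate}
\item There is an element $(m_R,\Psi_R)\in\sL_\CJ(R)$. For $B\in\Nor$, the map
\[
(\Spf R)(B)\times\sK_\CJ(B)\to\sL_\CJ(B),\qquad(m,a)\mapsto(m,a\Psi_R(m)),
\]
is bijective.
\item Define $\sL_\CJ$ on $\Art$ to be $\Spf R\times\sK_\CJ$. There is a unique action of $\sK_\CJ$ on this functor which induces \eqref{eq-conj} on $\Nor$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) Choose any $(m_R,\Psi')\in\sL_\GL(R)$. By Lemma \ref{lem-C}(1), we may apply Lemma \ref{lem-coset} and write $\Psi'=a\Psi''$, with $a\in\GL(\BW(R))$ and $\Psi''$ in $H$. The reduction $\bar a\in\GL(W)$ lies in $H(K_0)$, since $b$ does. Then $\Psi_R=\bar a\Psi''$ works for $\CH$, by \eqref{eq-LH}, and its image works for $\CG$. Bijectivity follows from Lemma \ref{lem-pointwise}, applied to the coordinates of $\Psi\Psi_R(m)^{-1}$.

(2) Uniqueness holds because $\sK_\CJ\times\sL_\CJ$ is ind-normal. Define $\sL_\CH\to\sL_\GL$ on $\Art$ as follows: given $(m,a)$, take the base change of the display $(m_R,\Psi_R)$ along $m$, and compose $F$ and $F_1$ with $a$. On $\Nor$ this is the inclusion \eqref{eq-LH}. By Lemma \ref{lem-ind}, the action on $\sL_\GL$ lifts to a morphism $\sK_\CH\times\sL_\CH\to\sL_\CH$.

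The following identities can be checked on $\Nor$. This morphism is an action. It commutes with multiplication by $\sK_\CZ$ on the second factor of $\sL_\CH$. An element $z\in\sK_\CZ$ acts as multiplication by $z\varphi(z)^{-1}$. Since $\sK_\CG=\sK_\CH/\sK_\CZ$, we get the action for $\CG$.
\end{proof}

Two choices of $\Psi_R$ differ by an element of $\sK_\CG(R)$. So $\sL_\CG$ and its action depend only on $(\CG,\mu,y,b)$.

\begin{defn}\label{def-deform}
We call $(y,b)$ a \emph{Dieudonn\'e $(\CG,\mu)$-display} over $k$. Its \emph{deformations} over $S\in\Art$ are the objects of the quotient groupoid $[\sL_\CG(S)/\sK_\CG(S)]$.
\end{defn}

This is the adjoint version, in matrix form, of the notion in \cite{Pa,Ho}. A $\CG$-shtuka $\CP$ over $k$ bounded by $\mu$ gives such a display. Namely, trivialize $\varphi^*\CP$, let $y$ be the modification $\CP$, and let $b$ be the Frobenius of $\varphi^*\CP$. The display of $x\in\sS(k)$ is obtained in this way from the adjoint pushout of the shtuka at $x$.

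\subsection{Universal deformations}
The pair $(y,b)$ determines a $\CJ$-shtuka over $k$, and hence a base point of an integral local Shimura variety \cite[\S25.1]{SW}. Let $\sT_\CJ$ be the formal completion at this point, taken over $\Spd\CO$. By \cite[\S\S3.6, 4.2, 5.3]{PR26}, such completions are unchanged under homomorphisms that induce isomorphisms of adjoint groups, and $\sT_\CH=\sT_{\ol\CH}\to\sT_\GL$ is a closed immersion. Also $\sT_\GL=\Spd U$ \cite[Theorem 25.1.2]{SW}.

Suppose that $(y,b)$ is the display of $x\in\sS(k)$. Let $A\in\Nor$ be the complete local ring of $\sS_\CO$ at $x$. The definition of a canonical model \cite[Conjecture 4.2.2]{PR24} and the results just quoted give
\[
\Spd A\simeq\sT_\CG\simeq\sT_\CH,
\]
compatibly with the $\CG$-shtukas.

Put $Z=\operatorname{per}^{-1}(X_\mu^{\mathrm{an}})\subset D_U$. The map $D_A\to D_U$ factors through $Z$, and both $D_A$ and $Z$ are \'etale over $X_\mu^{\mathrm{an}}$. So $D_A\to Z$ is an \'etale monomorphism with closed image. Therefore
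\begin{equation}\label{eq-comp}
D_A\text{ is a connected component of }Z.
\end{equation}

A point $s$ of $A$ gives a deformation $\sG_s$ of $\sG_0$. Its Tate module comes from a crystalline representation with values in $\CH(\BZ_p)$, and the framing $\epsilon$ identifies the associated $H$-isocrystal with $b$. By (K3), $\fD(T_p\sG_s)$ comes from an $\CH$-torsor. Since $s$ specializes to the base point, this torsor has a trivialization $e(s)$ lifting $\epsilon$. As $H$ contains the scalars, Lemma \ref{lem-BK} shows that $\sG_s$ is represented by
\begin{equation}\label{eq-ls}
\ell_s:=\ell_{e(s)}\in\sL_\CH(\CO_L).
\end{equation}

\begin{thm}\label{thm-ST}
There is an element $\ell_A\in\sL_\CH(A)$ such that $\ell_A(s)\in\sK_\CH(\CO_L)\cdot\ell_s$ for all points $s$, and such that
\[
\sK_\CJ\times\Spf A\longrightarrow\sL_\CJ,\qquad(h,a)\longmapsto h\cdot\ell_A(a),
\]
is an isomorphism of functors on $\Art$, both for $\CJ=\CH$ and for $\CJ=\CG$.
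\end{thm}
\begin{proof}
\emph{Step 1: construction of $\ell_A$.} By \eqref{eq-dJ} we have a map $U\to A$. Let $\ell\in\sL_\GL(A)$ represent the corresponding deformation. For each point $s$, there is $h_s\in\sK_\GL(\CO_L)$ with $h_s\cdot\ell(s)=\ell_s$. By Lemma \ref{lem-delta}, the element $h_s\delta(\ell)(s)=\delta(\ell_s)$ lies in $H$. So Lemma \ref{lem-coset} gives $h\in\GL(\BW(A))$ with $h\delta(\ell)\in H(\BO(A))$.

It follows that $h(s)h_s^{-1}\in\ol\CH(\BW(\CO_L))$. Hence the reduction $\bar h$ lies in $\ol\CH(W)$. Replacing $h$ by $\bar h^{-1}h$, we may assume that $h\in\sK_\GL(A)$. Then $h(s)h_s^{-1}\in\sK_\CH(\CO_L)$ for all $s$.

Put $\ell_A=h\cdot\ell=(m_A,\Psi_A)$, so that $\ell_A(s)\in\sK_\CH(\CO_L)\cdot\ell_s$. Then $\Psi_A$ lies in $H$, and $m_A$ maps $\Spec A[1/p]$ into $X_\mu$. Since $A$ is normal and $\BM\to\Gr$ is finite, $m_A$ lifts to $\BM$. Since $\BM(k)\to\Gr(k)$ is injective, the lift sends the closed point to $y$. Thus $\ell_A\in\sL_\CH(A)$.

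\emph{Step 2: for $B\in\Nor$ and $\ell\in\sL_\CH(B)$, the map $f_\ell\colon D_B\to D_U$ factors through $D_A$.} As $D_B$ is reduced, we may assume that $B=\CO_L$. By \eqref{eq-per} and Lemma \ref{lem-delta}, the point $f_\ell$ lies in $Z$.

Write $\sL_\CH=\bigcup_N\Spf B_N$, where the $B_N$ are power series rings over $R$. The spaces $D_{B_N}$ are connected and nested, so they all map into one connected component $Z_0$ of $Z$. Modulo any given power of $p$, our $\ell$ is congruent to an $\CO_L$-point of some $B_N$. Hence $f_\ell$ is a $p$-adic limit of points of $Z_0(L)$, and so it lies in $Z_0$. Taking $\ell=\ell_A(s)$ and using \eqref{eq-comp}, we find that $Z_0=D_A$.

\emph{Step 3: the case $\CJ=\CH$.} Consider the morphisms
\[
\sK_\CH\times\Spf A\longrightarrow\sL_\GL\longleftarrow\sL_\CH .
\]
Both are injective on $B$-points for $B\in\Nor$. For the first one, this holds because $\sK_\GL$ acts freely and $D_A\to D_U$ is a closed immersion. By Step 1, the image of the first is contained in that of the second.

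Conversely, let $\ell\in\sL_\CH(B)$. By Step 2 and \eqref{eq-dJ}, the map $U\to B$ factors through some $a\colon A\to B$. So $\ell=h\cdot\ell_A(a)$ with $h\in\sK_\GL(B)$. By Lemma \ref{lem-delta}, $h=\delta(\ell)\delta(\ell_A(a))^{-1}$ lies in $H$. Therefore $h\in\sK_{\ol\CH}(B)=\sK_\CH(B)$.

So the two images agree. Both functors are ind-normal. Lemma \ref{lem-ind} gives morphisms in both directions, and its uniqueness statement shows that they are mutually inverse.

\emph{Step 4: the case $\CJ=\CG$.} For $S\in\Art$, every element of $\sK_\CZ(S)$ is killed by a power of $\varphi$. So $z\mapsto z\varphi(z)^{-1}$ is a bijection of $\sK_\CZ(S)$. The orbits of $\sK_\CZ(S)$ on $\sL_\CH(S)$ are therefore the fibers of $\sL_\CH(S)\to\sL_\CG(S)$. Now divide the isomorphism of Step 3 by $\sK_\CZ$.
\end{proof}

\section{Integral models of Shimura varieties of abelian type}\label{sec-global}

\subsection{Extending torsors}
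Let $Y$ be a normal flat $\CO_E$-scheme of finite type. For $x\in Y(k)$, let $A_x\in\Nor$ be the complete local ring of $Y_\CO$ at $x$. We will use the following observation.
\begin{itemize}
\item[($*$)] A section over $Y_E$ of a separated $Y$-scheme of finite type extends over $Y$, provided that it extends after base change to every $A_x$.
\end{itemize}
Indeed, the closure of the section commutes with flat base change. By \eqref{eq-dJ}, it follows that a function on $Y_E$ which is integral at all points of $Y(\CO_L)$, for all $L$, is regular on $Y$.

For a connected affine open $\Spec B\subset Y$, let $B^+$ be an absolute integral closure of $B$. Its $p$-adic completion $B_\infty$ is a perfectoid ring.

\begin{prop}\label{prop-ext}
Let $\CJ$ be a smooth affine group scheme over $\BZ_p$, and let $P$ be a $\CJ$-torsor over $Y_E$. For each $s\in Y(\CO_L)$, let a $\CJ(\CO_C)$-orbit $P_s^+\subset P_s(C)$ be given. Assume the following.
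\begin{itemize}
\item[(a)] For each $B$ as above, the pullback of $P$ to $B_\infty[1/p]$ extends to a $\CJ$-torsor over $B_\infty$. This extension induces $P_s^+$ under every map $B^+\to\CO_C$ that extends a point $s$.
\item[(b)] For each $x\in Y(k)$, there is an analytic section $e_x$ of $P$ over $D_{A_x}$ with $e_x(s)\in P_s^+$ for all points $s$.
\end{itemize}
Then $P$ extends uniquely to a $\CJ$-torsor over $Y$ whose set of $\CO_C$-points above each $s$ is $P_s^+$. Each $e_x$ is an $A_x$-point of this torsor.
\end{prop}
\begin{proof}
Uniqueness follows from the statement about functions above. So we may assume that $Y=\Spec B$.

Suppose first that $\CJ$ is a general linear group, so that $P$ is given by a projective $B[1/p]$-module $V$. By (a) and Beauville--Laszlo gluing, there is a finite projective $B^+$-lattice in $V\otimes_BB^+$ which induces the orbits $P_s^+$. It descends to a projective lattice $V'\subset V\otimes_BB'$, for some normal subring $B'\subset B^+$ which is finite over $B$. Put $V_0=V\cap V'$. This is a finite $B$-module, and $V_0[1/p]=V$.

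Fix $x$ and write $A=A_x$. The map $B\to A$ is regular, so $A'=B'\otimes_BA$ is a finite product of rings in $\Nor$. By flatness,
\[
V_0\otimes_BA=(V\otimes_BA)\cap(V'\otimes_BA).
\]
The pullback of $e_x$ is a basis of $V'$ at every point of $A'$. By \eqref{eq-dJ}, it is an $A'$-basis of $V'\otimes_BA$. Applying the trace $A'\to A$, we see that its members lie in $V\otimes_BA$. They form an $A[1/p]$-basis, since they do so after the finite surjective base change to $A'[1/p]$. As $A[1/p]\cap A'=A$, they form an $A$-basis of $V_0\otimes_BA$. So $V_0$ is projective and has the required properties.

In general, choose a closed embedding $\CJ\subset\GL_r$, and extend the pushout of $P$ to a $\GL_r$-torsor $\CP'$ as above. Then $P$ is a section over $Y_E$ of $\CP'/\CJ$, which is a separated scheme by \cite{Ana}. The points $e_x\in\CP'(A_x)$ extend this section over every $A_x$. We conclude by ($*$).
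\end{proof}

To check (a) we use the theorem of G\"uthge \cite{Gu}. It says that $\CG$-torsors over $\Ainf(B_\infty)$ are equivalent to compatible families of $\CG$-torsors on the spaces $\mathcal Y_{[0,\infty)}(S)$, for perfectoid $S$ over $\Spd B_\infty$. It also identifies $\CG$-shtukas over $\Spd B_\infty$ with Breuil--Kisin--Fargues $\CG$-torsors over $\Ainf(B_\infty)$.

There is a Frobenius equivariant map $\theta_\infty\colon\Ainf(B_\infty)\to W(B_\infty)$, whose ghost components are the maps $\theta\varphi^i$. If $\xi$ generates $\ker\theta$, then $\theta\varphi^i(\xi)$ is a unit of $B_\infty[1/p]$ for all $i\ge1$.

\subsection{The higher local models}\label{sub-higher}
View $X_\mu\times G^n$ as a trivial left $\CG_n$-torsor over $X_\mu$. To $m\in\BM(\CO_L)$, attach the $\CG_n(\CO_C)$-orbit in $G^n(C)$ which contains the image of $\CC_m^\CG$ under the first $n$ ghost maps.

\begin{prop}\label{prop-Mn}
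These orbits come from a $\CG_n$-torsor $\BM_n\to\BM$. The action \eqref{eq-action} extends to an action of $\CG_{n+1}$ on $\BM_n$. For each display $(y,b)$ over $k$, taking ghost components defines a formally smooth map $\tau_n$ from $\sL_\CG$ to a formal completion of $\BM_{n,\CO}$. This map is equivariant with respect to $\sK_\CG\to\CG_{n+1}$.
\end{prop}
\begin{proof}
We apply Proposition \ref{prop-ext} with $Y=\BM$. The tautological modification over $\Spd B_\infty$ comes from a $\CG$-torsor over $\Ainf(B_\infty)$. In any representation, its trivialization away from $\xi$ has poles of bounded order. By full faithfulness, the trivialization is therefore defined over $\Ainf(B_\infty)[1/\xi]$. At a point $m$, this modification is given by $g_m$. Base change along $\theta_\infty\circ\varphi$ to $W_n(B_\infty)$, take the Greenberg transform, and pass from right to left torsors by inversion. This gives (a). The elements $\Psi_R$ of Proposition \ref{prop-L} give (b).

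The scheme $\CG_{n+1}\times\BM_n$ is normal, and $\BM_n\to\BM$ is affine. So the action extends if it preserves $\CO_L$-points for all $L$. This follows from Lemma \ref{lem-C}(2), since $\CG(\BW(\CO_L))\to\CG_{n+1}(\CO_L)$ is surjective.

By Proposition \ref{prop-ext}, $\Psi_R$ trivializes $\BM_n$ over $R$. Let $\wh\CG_n$ be the completion of $\CG_{n,\CO}$ at $1\in\CG_n(k)$. In this trivialization, $\tau_n$ is the map
\[
\Spf R\times\sK_\CG\longrightarrow\Spf R\times\wh\CG_n .
\]
In \'etale coordinates, it keeps the first $n$ Witt components of each entry. It is therefore formally smooth. Equivariance is checked on $\Nor$, by comparing \eqref{eq-conj} with \eqref{eq-action}.
\end{proof}

In particular, $\BM_n(k)$ is the quotient of $\bigcup_{y\in\BM(k)}\CC_y^\CG\subset G(K_0)$ by left multiplication by the kernel of $\CG(W)\to\CG(W_n(k))$. The group $\CG_{n+1}(k)$ acts by $b\mapsto hb\varphi(h)^{-1}$.

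\subsection{Proof of Theorem \ref{thm-main}}
Part (2) is Theorem \ref{thm-ST} for $\CJ=\CG$. We prove (1) and (3).

\subsubsection{The torsor $\wt\sS_n$}
We take $P_\dR$ to be the algebraic filtered $G$-torsor which \cite[Theorem 1.1]{DLLZ} attaches to the de Rham $\CG(\BZ_p)$-local system on $\Sh$. We apply Proposition \ref{prop-ext} to $Y=\sS$, $\CJ=\CG_{n+1}$ and $P=P_\dR^{n+1}$.

Let $s\in\sS(\CO_L)$. The shtuka on $\sS$ gives a Breuil--Kisin--Fargues $\CG$-torsor $\CP_s$ over $\Ainf(\CO_C)$. By the construction of the shtuka on $\Sh$ \cite[\S2.6]{PR24}, the base change of $\varphi^*\CP_s$ to $C$ along $\theta$ is $P_{\dR,s}\otimes C$. Frobenius identifies the base change along each $\theta\varphi^i$ with the same torsor. We let $P_s^+$ be the set of sections of $\varphi^*\CP_s$ over $W_{n+1}(\CO_C)$. Explicitly, let $e$ trivialize $\varphi^*\CP_s$, with Frobenius matrix $\Psi_e$. Then $P_s^+$ is the orbit of $(e_0,\dots,e_n)$, where
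\begin{equation}\label{eq-ei}
e_0=\theta(e),\qquad e_{i+1}=e_i\cdot\theta\varphi^i(\Psi_e).
\end{equation}
By G\"uthge's theorem, the same construction can be made over $\Ainf(B_\infty)$. This gives (a).

For (b), fix $x\in\sS(k)$ and use the notation of Theorem \ref{thm-ST}. Over $D_A$, the local system is that of the local Shimura variety, which is associated with the constant isocrystal $b$. So the framing $\epsilon$ trivializes $P_\dR$ over $D_A$. For $\ell=(m,\Psi)$ in $\sL_\CH$, define a tuple $\mathbf e(\ell)=(e_0,\dots,e_n)$ by
\[
e_0=\epsilon\cdot w_0(\delta(\ell))^{-1},\qquad e_{i+1}=e_i\cdot w_i(\Psi),
\]
where $H$ acts through $G$. Lemma \ref{lem-delta} gives $\mathbf e(h\cdot\ell)=\mathbf e(\ell)h^{-1}$.

Let $s$ be a point of $A$. Scalars act trivially through $G$. So (K3) and Lemma \ref{lem-BK} show that $\mathbf e(\ell_s)$ is the tuple \eqref{eq-ei} for the trivialization $e(s)$ used in \eqref{eq-ls}. Since $\ell_A(s)\in\sK_\CH(\CO_L)\cdot\ell_s$, the analytic section $\mathbf e(\ell_A)$ takes its value at $s$ in $P_s^+$. This proves (b). The same comparison shows that $q(e_0)=m_A$ for this section.

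We obtain a $\CG_{n+1}$-torsor $\pi_n\colon\wt\sS_n\to\sS$, which is trivialized over $A$ by $\mathbf e(\ell_A)$.

\subsubsection{The map $q_n$ and its smoothness}
In this trivialization, the map \eqref{eq-generic} is the generic fiber of
\[
\CG_{n+1}\times\Spec A\longrightarrow\BM_n,\qquad(h,a)\longmapsto h\cdot\tau_n(\ell_A)(a).
\]
By ($*$), it extends to an equivariant map $q_n\colon\wt\sS_n\to\BM_n$. The torsor $P_\dR$ and the shtuka are compatible with change of $\rK^p$ and with the Hecke action. By uniqueness, so are $\wt\sS_n$ and $q_n$. For the same reason, they are compatible with change of $n$.

On generic fibers $q_n$ is smooth, since it is an equivariant map from a smooth variety to a homogeneous space. On special fibers, equivariance reduces us to the points $(1,x)$. There we have a commutative diagram of functors on $\Art$:
\[
\xymatrix{
\sK_\CG\times\Spf A\ar[r]^-{\sim}\ar[d]&\sL_\CG\ar[d]^{\tau_n}\\
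\wh\CG_{n+1}\times\Spf A\ar[r]^-{q_n}&\Spf R\times\wh\CG_n .}
\]
The top arrow is the isomorphism of Theorem \ref{thm-ST}. The left arrow is surjective on $S$-points for all $S\in\Art$. The right arrow is formally smooth by Proposition \ref{prop-Mn}. Hence the bottom arrow has the lifting property for surjections in $\Art$, and $q_n$ is smooth. Its relative dimension is $(n+1)\dim G-n\dim G=\dim G$. This proves (1).

\subsubsection{\'Etale neighborhoods}
Part (3) follows by a standard argument, cf.\ \cite[\S4.2]{KP}. By Lang's theorem, $x$ lifts to some $\tilde x\in\wt\sS_0(k')$. Put $z=q_0(\tilde x)$. In the tangent space of the special fiber at $\tilde x$, the subspaces $\ker d\pi_0$ and $\ker dq_0$ both have dimension $\dim G$. So they have a common complement. Choose $\dim G$ functions vanishing at $\tilde x$ whose differentials cut out this complement. Near $\tilde x$, their zero locus is \'etale over both $\sS$ and $\BM$. This completes the proof of Theorem \ref{thm-main}.\qed

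\begin{proof}[Proof of Corollary \ref{cor-strata}]
Smooth pullback commutes with taking closures, and it preserves each of the listed properties. These properties also descend along the smooth surjection $\pi_n$. This proves the first assertions.

If $x$ has display $(y,b)$, then $q_1(\pi_1^{-1}(x))$ is the orbit of $b$ in $\BM_1(k)$. The EKOR stratum of $x$ records $b$ up to twisted conjugation by $\CG(W)$ and multiplication by the pro-unipotent radical of $\CG(W)$ \cite[\S6]{HR}. So the EKOR strata are the nonempty $\sS_Y$, where $Y$ runs over the orbits on $\BM_{1,k}$ of the smooth group $R_u(\CG_k)\rtimes\CG_{2,k}$. Orbits are smooth, and their closures are unions of orbits.
\end{proof}

\appendix
\section{Parahoric group schemes and minuscule representations}\label{app}

For tame groups, embeddings of the following kind are constructed in \cite[Proposition 1.3.3]{KP}. We use the same method, which goes back to \cite{BT}, and allow wild ramification and $p=2$.

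\begin{thm}\label{thm-app}
Let $(\CG,\mu)$ come from a Shimura datum of abelian type. There are a central extension $H\to G$, a lift of $\mu$ with the same reflex field, and a faithful representation $H\to\GL(\Lambda_{\BQ_p})$, with the following properties. Here $\CH$ denotes the parahoric group scheme of $H$ corresponding to $\CG$.
\begin{enumerate}
\item The group $H$ contains the scalars, and the weights of $\mu$ on $\Lambda$ lie in $\{0,1\}$.
\item The map $\CH\to\CG$ is smooth and surjective, with central kernel.
\item The closure $\ol\CH$ of $H$ in $\GL(\Lambda)$ is a smooth quasi-parahoric group scheme, with neutral component $\CH$.
\end{enumerate}
\end{thm}

\subsection{The group and the lattice}
Write $G=\prod\Res_{F/\BQ_p}G_F$, with each $G_F$ absolutely simple. By \cite[1.3.9, 2.3.7, 2.3.8]{De}, each factor inherits from the global datum a type $A$, $B$, $C$, $D^{\mathbb R}$ or $D^{\mathbb H}$, and a Galois stable set $\Omega$ of minuscule representations of its simply connected cover. In the respective cases, $\Omega$ consists of:
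\begin{itemize}
\item the standard representation and its dual;
\item the spin representation;
\item the standard representation;
\item the two half-spin representations;
\item the vector representation.
\end{itemize}
Each nontrivial geometric component of $\mu$ has two rational weights on each member of $\Omega$, and these differ by $1$.

Let $Z_F$ be the induced torus with character group $\BZ[\Omega]$. Let $H_F$ be the pushout of $G_F^{\mathrm{sc}}$ along the map $Z(G_F^{\mathrm{sc}})\to Z_F$ given by the central characters. Then $H_F$ has center $Z_F$, and it acts faithfully on the sum of the members of $\Omega$. Some multiple $V_F$ of this sum is defined over $F$. Put $H=\prod\Res_{F/\BQ_p}H_F$ and $V=\bigoplus V_F$.

There is a unique lift of $\mu$ whose smallest weight on each absolutely irreducible constituent of $V$ is $0$. By uniqueness, its reflex field is that of $\mu$. So (1) holds for $V$.

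Over $K_0$ the group $H$ is quasi-split. Choose a maximal split torus whose apartment contains the point defining $\CH$. Let $T$ be its centralizer and $U_a$ the root groups, with models $\CT$ and $\CU_a$ in $\CH$. The tori $Z(H)$ and $T/Z(H)$ are induced, so $T\simeq Z(H)\times T/Z(H)$ is induced. On big cells, $\CH\to\CG$ is therefore a projection with smooth fibers. Since $\CG$ has connected fibers, (2) follows.

Let $\fA\subset\End(V)_{K_0}$ be the $W$-span of $\CH(W)$. It is a finite $W$-algebra, stable under Frobenius. So $\fA=\Lambda_W$ for a $\BZ_p$-algebra $\Lambda\subset\End(V)$. Let $H$ act on $\Lambda_{\BQ_p}$ by left multiplication. This representation is faithful and embeds in a multiple of $V$, so (1) holds for it. The scheme $\ol\CH_W$ is the closure of $H_{K_0}$ in the unit group scheme $\fA^\times$, and $\CH$ maps to $\ol\CH$ by \cite[1.7.6]{BT}.

\subsection{The proof of Theorem \ref{thm-app}(3)}
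By \cite{Lan}, the extended building of $H_{K_0}$ injects equivariantly into the space of norms on $V_{K_0}$. A norm preserved by $\CH(W)$ is preserved by $\fA^\times$. Hence $\ol\CH(W)$ lies between $\CH(W)$ and the stabilizer of the point defining $\CH$. In particular,
\begin{equation}\label{eq-Ua}
U_a(K_0)\cap\fA=\CU_a(W).
\end{equation}
A smooth affine model is determined by its $W$-points \cite[1.7]{BT}. So it remains to prove that $\ol\CH$ is smooth. By \cite[2.2.3, 2.2.5]{BT}, it is enough to show that the closures of $T$ and of the $U_a$ are smooth.

\emph{The torus.} Let $K/K_0$ be a finite Galois extension splitting $T$, and let $\CT_K$ be the split torus over $\CO_K$ extending $T_K$. For each subextension $K'$, the submodule $\CO_{K'}\subset\prod_{K'\to K}\CO_K$ is saturated over $W$. Since $T$ is induced, it follows that $\CT\to\Res_{\CO_K/W}\CT_K$ is a closed immersion.

The weights $\lambda$ of $V$ generate $X^*(T)$. So $\CT\to\prod_\lambda\Res_{\CO_K/W}\mathbb G_m$ is also a closed immersion. It factors through the closed subgroup $(\fA\cap\mathfrak B)^\times$ of $\fA^\times$, where $\mathfrak B$ is the $K_0$-algebra generated by $T$. Hence $\CT\to\fA^\times$ is a closed immersion.

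\emph{The root groups.} We may work in one factor $\Res_{K/K_0}H_K$ of $H_{K_0}$. If $U_a=1+\operatorname{Lie}U_a$ inside $\End(V)_{K_0}$, then its closure is the vector group $1+(\operatorname{Lie}U_a\cap\fA)$, which is smooth.

Root vectors have square zero in a minuscule representation. Root vectors of two orthogonal roots have product zero in the standard representation of type $A$ and in its dual. The same is true for the roots $\varepsilon_i\pm\varepsilon_r$ in the half-spin representations of type $D_r$. So only two cases remain:
\begin{itemize}
\item $a$ is a short root of a non-split even orthogonal group, acting through the vector representation;
\item $a$ is a multipliable root of an odd unitary group.
\end{itemize}

In both cases, let $K'/K$ be the quadratic splitting field. The natural representation decomposes as $V_0\oplus\bigoplus_{j\ne0}V_j$. Here $V_0\simeq K'$ has weight $0$, and $V_j$ is a line, over $K$ or $K'$ respectively, of weight $a_j=-a_{-j}$. We have $a=a_i$ for some $i$. Fix a generator $v$ of $V_{-i}$. For an endomorphism $g$, let $z(g)$ be the $V_0$-component of $gv$.

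By \cite[4.3.2, 4.3.5]{BT}, the function $z$ identifies $\CU_a/\CU_{2a}$ with the vector group of a fractional ideal $\fa\subset K'$, and $\CU_a\to\fa$ has a section $\varsigma$ as a map of schemes. Here $\CU_{2a}=1$ in the orthogonal case. In the unitary case, $\CU_{2a}$ is closed in $\fA^\times$, by \eqref{eq-Ua} and the case already treated.

We claim that $z(\fA)\subset\fa$. Choose positive roots so that $v$ is a highest weight vector. A $W$-point of the big cell can then be written $g=u_au'g'$, with the following factors.
\begin{itemize}
\item The element $u_a$ lies in $\CU_a(W)$.
\item The element $u'$ is a product of elements of the groups $U_{a_i+a_j}$ with $j\ne\pm i$. It preserves $\bigoplus_{j\ne0}V_j$ and does not change the $V_{-i}$-component.
\item The element $g'$ multiplies $v$ by a unit.
\end{itemize}
So $z(g)$ is a unit multiple of $z(u_a)$, and it lies in $\fa$. The scheme $\CH_W$ is smooth, and its big cell is fiberwise dense. Hence $z(\CH(W))\subset\fa$, which proves the claim.

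It follows that $\CU_a$ maps isomorphically onto the closed subscheme
\[
\{g\in\fA^\times:\varsigma(z(g))^{-1}g\in\CU_{2a}\}.
\]
The closure of $U_a$ is therefore the smooth scheme $\CU_a$. This completes the proof.\qed

\end{document}
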